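# The Ekedahl–Shepherd-Barron–Taylor conjecture for foliations with non-positive canonical class

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ekedahl–Shepherd-Barron–Taylor conjecture predicts that a foliation which is closed under $p$-th powers for almost all primes is algebraically integrable. We prove it, in every dimension and every rank, for log canonical foliated pairs whose log canonical class is anti-nef or has numerical dimension zero. This follows from an inequality that holds for every foliation satisfying the arithmetic hypothesis, whatever its singularities: the rank of the transcendental part is at most the numerical dimension of its canonical class.

## 1. Introduction

Varieties are complex. Throughout, *$p$-closed* means closed under $p$-th powers for almost all primes (see §2). Algebraically integrable foliations are $p$-closed. The converse is the nonlinear form of the Grothendieck–Katz $p$-curvature conjecture.

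**Conjecture** (Ekedahl–Shepherd-Barron–Taylor [ESBT99]). *Every $p$-closed foliation is algebraically integrable.*

### Previous results

Extending work of the Chudnovskys [CC85] and André [And04], Bost [Bos01] proved that a leaf through an algebraic point of a $p$-closed foliation over a number field is algebraic if it has the Liouville property. This applies when the leaves can be uniformized by Euclidean spaces. Examples are invariant foliations on commutative algebraic groups and regular foliations with numerically flat tangent bundle [DPPT24]. Lam and Litt [LL26] treat certain isomonodromy foliations.

To my knowledge, the general results whose hypothesis is the sign of the canonical class $K_{\mathcal F}$ all concern **corank one**. In corank one the conjecture is known in the following cases.

- $K_{\mathcal F}\equiv0$, $\mathcal F$ is canonical, and $X$ is projective and klt. This is due to Druel [Dru21] and Druel–Ou [DO22], following Loray–Pereira–Touzet [LPT18].
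- $X$ is smooth and projective, $-K_{\mathcal F}$ is nef, and $\mathcal F$ is canonical or has local holomorphic first integrals (Liu [Liu26b, Theorem B]).
- $X$ is a projective threefold, $(\mathcal F,\Delta)$ is log canonical, and $-(K_{\mathcal F}+\Delta)$ is nef [Liu26b, Theorem C].

The last two results are deduced from the first, which rests on the structure theory of corank one foliations. Liu also proves the conjecture for corank one foliations that have a compact leaf [Liu26a] or are transversely affine [Liu26b].

### New results

We remove the restrictions on the corank, the dimension and the singularities of $X$. Write $\nu$ for the numerical dimension.

**Theorem A.** *Let $(\mathcal F,\Delta)$ be a log canonical foliated pair of any rank on a normal projective variety. Suppose that either*

1. *$-(K_{\mathcal F}+\Delta)$ is nef, or*
2. *$K_{\mathcal F}+\Delta$ is pseudo-effective and $\nu(K_{\mathcal F}+\Delta)=0$.*

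*If $\mathcal F$ is $p$-closed, then $\mathcal F$ is algebraically integrable.*

Thus the conjecture holds for all log canonical Fano foliations and all log canonical foliations with $K_{\mathcal F}\equiv0$. On $\mathbb P^n$ it holds for every log canonical foliation whose degree is at most its rank.

Theorem A comes from a result with no hypothesis on singularities or positivity. Let $\mathcal F^a\subset\mathcal F$ denote the algebraic part of $\mathcal F$.

**Theorem B.** *Let $\mathcal E\subset\mathcal F$ be foliations on a smooth projective variety, and put $\mathcal E_0=\mathcal E\cap\mathcal F^a$. Then $K_{\mathcal E}-K_{\mathcal E_0}$ is pseudo-effective. If $\mathcal F$ is $p$-closed, then*
$$\nu(K_{\mathcal E}-K_{\mathcal E_0})\ \ge\ \operatorname{rk}\mathcal E-\operatorname{rk}\mathcal E_0 .$$
*In particular, every $p$-closed foliation satisfies $\nu(K_{\mathcal F}-K_{\mathcal F^a})\ge\operatorname{rk}\mathcal F-\operatorname{rk}\mathcal F^a$.*

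The pseudo-effectivity is a variant of results of Campana–Păun [CP19], and we reprove it along the way. The inequality is new. For pairs it takes the following form.

**Theorem C.** *Let $(\mathcal E,\Delta)$ be a foliated pair on a normal projective variety $X$ such that*

$(*)$ *$a(\Pi,\mathcal E,\Delta)\ge-1$ for every prime divisor $\Pi$ over $X$ that is not $\mathcal E^a$-invariant.*

*Let $P$ be a nef $\mathbb Q$-Cartier divisor such that $K_{\mathcal E}+\Delta+P$ is pseudo-effective. Then every $p$-closed foliation $\mathcal F\supset\mathcal E$ satisfies*
$$\operatorname{rk}\mathcal E-\operatorname{rk}(\mathcal E\cap\mathcal F^a)\ \le\ \nu(K_{\mathcal E}+\Delta+P).$$

Log canonical pairs satisfy $(*)$. Since $\mathcal E$ need not be $p$-closed, we also obtain a nonlinear analogue of Katz's conjectural description of differential Galois groups by $p$-curvatures [Kat82]. Let $\overline{\mathcal E}$ be the foliation defined by the rational first integrals of $\mathcal E$. It describes the Zariski closures of the very general leaves of $\mathcal E$.

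**Corollary D.** *Let $(\mathcal E,\Delta)$ satisfy $(*)$ and one of the two numerical hypotheses of Theorem A. Then $\overline{\mathcal E}$ is the smallest $p$-closed foliation containing $\mathcal E$. Moreover, the conjecture holds for every foliation generated, under sums and Lie brackets, by such subfoliations $\mathcal E$.*

We do not prove the full conjecture. The first case beyond Theorem A already contains the Grothendieck–Katz conjecture for projective curves. Indeed, a connection on a vector bundle $V$ over a curve of genus at least two defines a regular rank one foliation on $\mathbb P(V\oplus\mathcal O)$ with $\nu(K_{\mathcal F})=1$. This foliation is algebraically integrable exactly when the monodromy is finite.

### Method

We do not uniformize the leaves or resolve the singularities of the foliation. We estimate Wronskians along the leaves, on average over the base point.

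1. On a purely transcendental leaf, polynomials of degree $\varepsilon k$ realize all $k$-jets for large $k$ (§3). This gives nonzero Wronskians.
2. A Plücker-type inequality bounds these Wronskians from above by intersection numbers of the canonical class (§§4, 5, 7).
3. For a $p$-closed foliation they have small denominators, so the product formula bounds them from below (§6).

Wronskians along foliations appear in [Per01, Ete21]. The denominator estimate is the one underlying [Bos01]. The product formula over finitely generated fields is in the spirit of [Mor00]. The passage to pairs in §8 follows a strategy of [Dru17], also used in [Liu26b, §5].

## 2. Conventions

A foliation on a normal variety $X$ is a saturated subsheaf $\mathcal F\subset T_X$ closed under the Lie bracket. Its canonical class is defined by $\mathcal O(-K_{\mathcal F})=\det\mathcal F$. The zero foliation has canonical class $0$.

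We call $\mathcal F$ *$p$-closed* if it has a model over a finitely generated ring $R\subset\mathbb C$ whose reduction at every maximal ideal is closed under $p$-th powers, where $p$ is the residue characteristic. This can be checked on any dense open subset, and on any model after enlarging $R$ [Liu26a, §3.1].

A foliation is *purely transcendental* if no positive-dimensional algebraic subvariety through a very general point is tangent to it. Every foliation can be written as $\mathcal F=\varphi^{-1}\mathcal G$, where $\varphi:X\dashrightarrow T$ is dominant with connected general fibres and $\mathcal G$ is purely transcendental [Dru17, Definition 2.3]. The *algebraic part* $\mathcal F^a$ is the foliation induced by $\varphi$. It is the largest algebraically integrable subfoliation of $\mathcal F$.

A *foliated pair* $(\mathcal F,\Delta)$ consists of a foliation and an effective $\mathbb Q$-divisor such that $K_{\mathcal F}+\Delta$ is $\mathbb Q$-Cartier. For a birational morphism $\pi:Z\to X$ write $K_{\mathcal F_Z}+\Delta_Z=\pi^*(K_{\mathcal F}+\Delta)$. The discrepancy $a(\Pi,\mathcal F,\Delta)$ is minus the coefficient of $\Pi$ in $\Delta_Z$. The pair is *log canonical* if the discrepancies are $\ge0$ for invariant divisors and $\ge-1$ for all others.

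Let $X$ be projective of dimension $n$, let $H$ be ample, and let $L$ be a pseudo-effective $\mathbb Q$-Cartier divisor. Put
$$I_s(L)=\sup\ M^s\cdot(\rho^*H)^{n-s}.$$
The supremum is over birational morphisms $\rho:X'\to X$ with $X'$ smooth and projective, and over nef $\mathbb Q$-divisors $M$ on $X'$ such that $\rho^*L-M$ is pseudo-effective.

An intersection number of nef classes does not decrease when one factor is replaced by a nef class that is larger in the pseudo-effective order. Hence $I_s(L)=L^s\cdot H^{n-s}$ for nef $L$. In general, $I_s$ is homogeneous of degree $s$ and monotone for the pseudo-effective order, and $I_1(L)\le L\cdot H^{n-1}$. The numerical dimension of [BDPP13] is
$$\nu(L)=\max\Big\{s:\ \inf_{\varepsilon\in\mathbb Q_{>0}}I_s(L+\varepsilon H)>0\Big\}.$$
It does not depend on $H$.

**Lemma 2.1.** *Let $\pi:Z\to X$ be a projective resolution and $G\ge0$ a $\pi$-exceptional $\mathbb Q$-divisor. If $L$, $\Lambda$ and $\pi^*L+G-\Lambda$ are pseudo-effective, then $\nu(L)\ge\nu(\Lambda)$.*

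*Proof.* Choose ample divisors $H$ on $Z$ and $A$ on $X$ with $\pi^*A-H$ big. Let $\rho:Z'\to Z$ and $M$ be as in the definition of $I_s(\Lambda+\varepsilon H)$, and put $\tau=\pi\rho$. Then $\tau^*(L+\varepsilon A)+\rho^*G-M$ is big, so it is $\mathbb Q$-linearly equivalent to some $B\ge0$.

The divisor $B-\rho^*G$ is anti-nef over $X$ and has effective push-forward. By the negativity lemma [KM98, Lemma 3.39] it is effective. Thus $\tau^*(L+\varepsilon A)-M$ is pseudo-effective. Since $M^s\cdot(\tau^*A)^{n-s}\ge M^s\cdot(\rho^*H)^{n-s}$, the lemma follows. ∎

## 3. Jets on transcendental leaves

Let $\mathcal G$ be a purely transcendental foliation of rank $r\ge1$ on $T$. Let $t_1,\dots,t_r\in\mathbb C(T)$ be functions whose differentials give a basis of $\mathcal G^*$ at the generic point. Let $\partial_1,\dots,\partial_r$ be the dual basis of $\mathcal G$. These fields commute, because their brackets lie in $\mathcal G$ and kill every $t_a$.

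Choose a smooth affine open set $T^\circ$ on which the $t_a$ and $\partial_a$ are regular. Choose finitely many generators $y_j$ of $\mathcal O(T^\circ)$, including the $t_a$. Let $f_D$ be the vector whose components are all the monomials of degree at most $D$ in the $y_j$.

**Proposition 3.1.** *Let $\varepsilon>0$. If $k$ is large and $D\ge\varepsilon k$, then the vectors $\partial^\alpha f_D$ with $|\alpha|\le rk$ are linearly independent over $\mathbb C(T)$.*

*Proof.* The argument is an induction in the style of the Nakai–Moishezon criterion. Let $x\in T^\circ$ be very general, and let $(O,\mathfrak m)$ be the ring of germs at $x$ of holomorphic functions on the leaf. This is the Noetherian ring of convergent power series in $t-t(x)$. For real $d\ge0$, let $\mathcal P_d\subset O$ be the image of the polynomials in $y$ of degree at most $d$.

Fix $\eta>0$. Call an ideal $I\subset O$ *good* if there is $c\ge0$ such that
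$$O=\mathcal P_{\eta j+c}+\mathfrak m^j+I\qquad\text{for all integers }j\ge0. \tag{3.1}$$
We claim that every ideal is good. If not, let $I$ be maximal among the ideals that are not good. Ideals of finite colength are good, so $\delta=\dim O/I\ge1$.

Choose an irreducible component of dimension $\delta$ of the analytic germ defined by $I$. Its Zariski closure in $T^\circ$ has dimension greater than $\delta$. Otherwise that closure would be a positive-dimensional algebraic subvariety through $x$ tangent to $\mathcal G$. Hence the image of $\mathcal P_d$ in $O/I$ has dimension at least $\binom{d+\delta+1}{\delta+1}$ for every integer $d\ge 0$.

On the other hand, the length of $O/(I+\mathfrak m^e)$ grows like $e^\delta$. Taking $d$ large and $e=\lceil d/\eta\rceil$, we find an element
$$g\in\mathcal P_d,\qquad g\notin I,\qquad g\in I+\mathfrak m^e.$$
By maximality, $I+(g)$ is good, with some constant $c$. We prove (3.1) for $I$, with the same $c$, by induction on $j$.

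Given $h\in O$, write $h\equiv a+gh_1\pmod{\mathfrak m^j+I}$ with $a\in\mathcal P_{\eta j+c}$. If $j\le e$, then $gh_1\in\mathfrak m^j+I$ and we are done. If $j>e$, induction gives $a_1\in\mathcal P_{\eta(j-e)+c}$ with $h_1\equiv a_1\pmod{\mathfrak m^{j-e}+I}$. Then $h\equiv a+ga_1\pmod{\mathfrak m^j+I}$, and $ga_1\in\mathcal P_{\eta j+c}$ because $d\le\eta e$. So $I$ is good, a contradiction.

Apply the claim to $I=0$ and $\eta=\varepsilon/(2r)$. For large $k$, the map $\mathcal P_D\to O/\mathfrak m^{rk+1}$ is onto. The rows of its matrix are the vectors $\partial^\alpha f_D(x)/\alpha!$ with $|\alpha|\le rk$. They are therefore independent at $x$, and hence at the generic point. ∎

## 4. A Plücker inequality

Fix $s\ge1$, and put
$$d_i=\binom{i+s-1}{s-1},\qquad N_i=d_0+\dots+d_i=\binom{i+s}{s}.$$
We will use the identities $(i+s)d_i=(i+1)d_{i+1}=sN_i$.

Let $\xi_1,\dots,\xi_s$ be commuting holomorphic vector fields on a complex manifold. Let $g_1,\dots,g_N$ be holomorphic maps from it to a finite-dimensional Hermitian space $V$. Define
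$$W_i=\bigwedge_{\mu=1}^N\ \bigwedge_{|\alpha|\le i}\frac{\xi^\alpha g_\mu}{\alpha!},\qquad 
\Theta_i=\big(\xi_a\bar\xi_b\log|W_i|^2\big)_{1\le a,b\le s},\qquad 
\theta_i=\frac{(\det\Theta_i)^{1/s}}{(i+1)NN_i}.$$
The matrix $\Theta_i$ is Hermitian and positive semidefinite where $W_i\neq0$. For $s=N=1$ the following inequality is an equality, by the classical infinitesimal Plücker formulas.

**Proposition 4.1.** *At every point where $W_k\ne0$,*
$$\frac{\log|W_k|^2}{NN_k}\ \le\ \frac{\log|W_0|^2}{N}+k\log s+\sum_{i=0}^{k-1}\Big(1-\frac{N_i}{N_k}\Big)\log\theta_i .$$

*Proof.* Work at the given point. For $i\le k$, let $V_i\subset V$ be the span of the $\xi^\alpha g_\mu$ with $|\alpha|\le i$. Put $V_{-1}=0$, and let $Q_i$ be the orthogonal complement of $V_{i-1}$ in $V_i$.

Let $S_i$ be the space of homogeneous polynomials of degree $i$ in $X_1,\dots,X_s$ with coefficients in $\mathbb C^N$. Declare the elements $X^\alpha e_\mu/\sqrt{\alpha!}$ to be orthonormal. The adjoint of multiplication by $X_a$ is $\partial/\partial X_a$. By Euler's identity,
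$$\sum_aX_a^*X_a=i+s\ \text{ on }S_i,\qquad \sum_aX_aX_a^*=i+1\ \text{ on }S_{i+1}. \tag{4.1}$$
Let $\Phi_i:S_i\to Q_i$ be the isomorphism sending $X^\alpha e_\mu$ to the orthogonal projection of $\xi^\alpha g_\mu$. Put $h_i=\det(\Phi_i^*\Phi_i)^{1/(Nd_i)}$.

Let $i<k$. The number $\xi_a\bar\xi_a\log|W_i|^2$ is the squared norm of the component of $\xi_aW_i$ orthogonal to $W_i$, divided by $|W_i|^2$. Equivalently, it is the squared Hilbert–Schmidt norm of the second fundamental form $V_i\to V_i^\perp$, which sends $\xi^\alpha g_\mu$ to the projection of $\xi_a\xi^\alpha g_\mu$. This map kills $V_{i-1}$ and equals $\Phi_{i+1}X_a\Phi_i^{-1}$ on $Q_i$.

Choose orthonormal eigenbases $(p_j)$ of $\Phi_i^*\Phi_i$ and $(p'_l)$ of $\Phi_{i+1}^*\Phi_{i+1}$, with eigenvalues $\lambda_j$ and $\lambda'_l$. Then
$$\operatorname{tr}\Theta_i=\sum_{j,l}c_{jl}\frac{\lambda'_l}{\lambda_j},\qquad c_{jl}=\sum_a|\langle X_ap_j,p'_l\rangle|^2 .$$
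By (4.1), $\sum_lc_{jl}=i+s$ and $\sum_jc_{jl}=i+1$. The total weight is $sNN_i$. The weighted inequality of arithmetic and geometric means gives
$$\operatorname{tr}\Theta_i\ \ge\ sNN_i\,h_{i+1}/h_i. \tag{4.2}$$

Now replace the frame $\xi$ by $A\xi$, where $A\in\mathrm{SL}_s(\mathbb C)$ is constant. The numbers $h_i$ do not change, since symmetric powers of $A$ have determinant one. The matrix $\Theta_i$ becomes $A\Theta_iA^*$, and $\inf_A\operatorname{tr}(A\Theta_iA^*)=s(\det\Theta_i)^{1/s}$. Applying (4.2) to all these frames gives
$$h_{i+1}/h_i\le(i+1)\theta_i. \tag{4.3}$$

Put $a_j=(|W_j|^2/|W_{j-1}|^2)^{1/(Nd_j)}$, with $W_{-1}=1$. Comparing Gram determinants gives
$$h_j=a_j\Big(\prod_{|\alpha|=j}\alpha!\Big)^{1/d_j}\ \ge\ a_j\,\frac{j!}{s^j}.$$
Together with (4.3) and $h_0=a_0$, this yields $a_j\le s^ja_0\prod_{i<j}\theta_i$. Take logarithms, multiply by $d_j/N_k$, and sum over $0\le j\le k$. ∎

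## 5. Wronskians along a subfoliation

In §§5–7 we prove Theorem B. Let $Z$ be the ambient smooth projective variety, of dimension $n$. Write $\mathcal F=\varphi^{-1}\mathcal G$ with $\varphi:Z\dashrightarrow T$ as in §2, and put
$$r=\operatorname{rk}\mathcal G,\qquad s=\operatorname{rk}\mathcal E-\operatorname{rk}\mathcal E_0,\qquad \Lambda=K_{\mathcal E}-K_{\mathcal E_0}.$$
If $s=0$ there is nothing to prove, so assume $1\le s\le r$.

**Frames.** At the generic point of $Z$, the differentials of elements of $\mathbb C(T)$ span $(\mathcal F/\mathcal F^a)^*$. This space surjects onto $(\mathcal E/\mathcal E_0)^*$. So we can choose $t_1,\dots,t_r\in\mathbb C(T)$ giving a basis of the former, such that $t_1,\dots,t_s$ give a basis of the latter. Define $y_j$ and $f=f_D$ as in §3, and regard them as functions on $Z$.

Complete $t_1,\dots,t_r$ to functions $t_1,\dots,t_{\operatorname{rk}\mathcal F}$ on $Z$ giving a basis of $\mathcal F^*$. Let $\partial_1,\dots,\partial_{\operatorname{rk}\mathcal F}$ be the dual commuting basis of $\mathcal F$. The first $r$ of these fields restrict on $\mathbb C(T)$ to the fields of §3.

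Similarly, complete $t_1,\dots,t_s$ to functions giving a basis of $\mathcal E^*$. Let $\xi_1,\dots,\xi_s$ be the first $s$ members of the dual basis of $\mathcal E$. They commute with each other. Put $\xi_a=\partial_a$ for $s<a\le r$.

The matrix $(\xi_at_b)_{a,b\le r}$ is unipotent. Hence $(\xi_a)_{a\le r}$ and $(\partial_a)_{a\le r}$ give bases of $\mathcal F/\mathcal F^a$ that differ by a matrix of determinant one.

For fields that need not commute, we write $\eta^\alpha=\eta_s^{\alpha_s}\cdots\eta_1^{\alpha_1}$.

**Lemma 5.1.** *Let $\eta_1,\dots,\eta_s$ be rational sections of $\mathcal E$ giving a basis of $\mathcal E/\mathcal E_0$, and put $W_i(\eta)=\bigwedge_{|\alpha|\le i}\eta^\alpha f/\alpha!$. If $\eta'\equiv A\eta\pmod{\mathcal E_0}$ with $A\in\mathrm{GL}_s(\mathbb C(Z))$, then*
$$W_i(\eta')=(\det A)^{iN_i/(s+1)}\,W_i(\eta).$$

*Proof.* Let $V_j$ be the $\mathbb C(Z)$-span of all vectors obtained by applying at most $j$ rational sections of $\mathcal E$ to $f$. Modulo $V_{j-1}$, the result of applying $j$ sections is multilinear and symmetric in them, because $\mathcal E$ is closed under brackets. It vanishes if one of them lies in $\mathcal E_0$: that field can be applied first, and it kills $f$.

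We obtain a surjection $\operatorname{Sym}^j(\mathcal E/\mathcal E_0)\to V_j/V_{j-1}$ at the generic point. If one of these maps with $j\le i$ is not injective, both sides of the formula vanish. Otherwise the change of basis in $V_i$ is block triangular, with determinant $\prod_{j\le i}\det\operatorname{Sym}^jA$. The exponent of $\det A$ is $\sum_{j\le i}jd_j/s=\binom{i+s}{s+1}=iN_i/(s+1)$. ∎

The same lemma, applied to $\mathcal F^a\subset\mathcal F$, gives
$$W^{\mathrm{full}}:=\bigwedge_{\alpha\in\mathbb N^r,\ |\alpha|\le rk}\frac{\xi^\alpha f}{\alpha!}\ =\bigwedge_{\alpha\in\mathbb N^r,\ |\alpha|\le rk}\frac{\partial^\alpha f}{\alpha!}. \tag{5.1}$$
By Proposition 3.1, $W^{\mathrm{full}}\neq0$ when $D\ge\varepsilon k$ and $k$ is large. The wedge product of any subset of its factors is then nonzero too.

Fix an effective very ample divisor $H$ on $Z$ that bounds the poles of all the $y_j$.

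**Lemma 5.2.** *In a suitable rational trivialization, the components of $W_i(\xi_1,\dots,\xi_s)$ are global sections of the line bundle*
$$L_i=N_i\Big(DH+\frac{i}{s+1}\Lambda\Big).$$

*Proof.* By Lemma 5.1, the expression $W_i(\eta)\otimes(\eta_1\wedge\dots\wedge\eta_s)^{-iN_i/(s+1)}$ does not depend on $\eta$. Since $\det(\mathcal E/\mathcal E_0)=\mathcal O(-\Lambda)$, it is enough to show that its poles are bounded by $N_iDH$.

At the generic point of any prime divisor, the torsion-free sheaf $\mathcal E/\mathcal E_0$ is free. Choose regular sections $\eta_a$ of $\mathcal E$ lifting a basis there, and a local equation $h$ of $H$. By the Leibniz rule,
$$h^{DN_i}W_i(\eta)=\bigwedge_{|\alpha|\le i}\eta^\alpha(h^Df)/\alpha!,$$
and the right side is regular. ∎

Take $\varepsilon>0$ rational and $D=\varepsilon k$, with $k$ large and divisible. Then $L_k$ has a nonzero section, so $\varepsilon H+\Lambda/(s+1)$ is pseudo-effective. Letting $\varepsilon\to0$ shows that **$\Lambda$ is pseudo-effective**. This is the first assertion of Theorem B.

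## 6. Arithmetic estimates

Assume from now on that $\mathcal F$ is $p$-closed. We always take $1\le D\le k$. The letter $C$ denotes a positive constant that may change from line to line. It depends on the fixed choices, but **not on $\varepsilon$, $D$ or $k$**.

### A model

The linear system $|H|$ embeds $Z\setminus H$ in an affine space. Choose an affine open set $U\subset Z\setminus H$ on which all the $t_a,\partial_a,\xi_a$ are regular, and on which $n$ of the affine coordinates, $z_1,\dots,z_n$, are étale coordinates.

Choose a finitely generated ring $R\subset\mathbb C$ such that all these data are defined over $\operatorname{Frac}R$. Choose a finitely generated $R$-subalgebra $B\subset\mathcal O(U)$ that is a model of $U$. After enlarging $R$ we may assume the following.

- $R$ is étale over a polynomial ring $\mathbb Z[u]$, where $u$ is a finite, possibly empty, list of variables. The domain $B$ is étale over $\mathbb Z[v]$, where $v=(u,z)$.
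- $B$ contains the $t_a$, the $y_j$ and all the affine coordinates. It is stable under the $\partial_a$ and the $\xi_a$.
- Modulo every maximal ideal of $R$, the span of $\partial_1,\dots,\partial_{\operatorname{rk}\mathcal F}$ is closed under $p$-th powers.

Modulo such a maximal ideal, $\partial_a^p$ is a linear combination of the $\partial_b$ and kills every $t_b$. So it is zero. Thus $\partial_a^pB$ lies in every maximal ideal of $B$ containing $p$. Since $B/pB$ is reduced and finitely generated over $\mathbb F_p$, we conclude that
$$\partial_a^pB\subset pB\qquad\text{for every prime }p. \tag{6.1}$$

Let $x_1,\dots,x_l$ generate the ring $B$ and include the $y_j$. Choose a nonzero $\gamma\in\mathbb Z[v]$ such that every $\gamma x_j$ is integral over $\mathbb Z[v]$. Then $B[1/\gamma]$ is finite étale over $\mathbb Z[v,1/\gamma]$.

**Lemma 6.1.** *There are a fixed integer $C_0$ and positive integers $\beta_k\le e^{Ck}$ such that the following hold for all $\alpha\in\mathbb N^r$ with $|\alpha|\le rk$.*

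1. *Each component of $\partial^\alpha f/\alpha!$ and of $\xi^\alpha f/\alpha!$ is a polynomial in $x$ of degree at most $C_0k$. Its coefficients lie in $\frac1{\alpha!}\mathbb Z$, and their absolute values have sum at most $e^{Ck}$.*
2. *Each component of $\beta_k\gamma^{C_0k}\,\partial^\alpha f/\alpha!$ is integral over $\mathbb Z[v]$.*

*Proof.* (1) Write each $\partial_ax_j$ and $\xi_ax_j$ as a fixed integer polynomial in $x$. Applying one derivation to a polynomial raises its degree by at most $C$. It multiplies the sum of the absolute values of the coefficients by at most $C$ times the degree. After $|\alpha|$ steps, the degree is at most $C_0k$ and the sum is at most $(Ck)^{|\alpha|}$. Finally, $k^{|\alpha|}/\alpha!\le e^{rk}$.

(2) Put
$$\beta_k=\prod_{p\mid\gamma}p^{rk}\cdot\prod_pp^{\lfloor rk/(p(p-1))\rfloor},$$
where the first product is over the finitely many primes dividing $\gamma$ in $\mathbb Z[v]$. Since $\sum_p\frac{\log p}{p(p-1)}$ converges, $\beta_k\le e^{Ck}$.

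Let $h$ be one of the components in question. By (1), $h$ is integral over $\mathbb Q[v]$. So its minimal polynomial over $\mathbb Q(v)$ has coefficients in $\mathbb Q[v]$. We show that no prime $p$ occurs in their denominators.

If $p\mid\gamma$, then $\beta_k/\alpha!$ is $p$-integral, and (1) shows that $h$ is integral over $\mathbb Z_{(p)}[v]$.

Suppose $p\nmid\gamma$. By (6.1), $\partial^\alpha B\subset p^{\sum_a\lfloor\alpha_a/p\rfloor}B$. Also
$$\operatorname{ord}_p(\alpha!)-\sum_a\lfloor\alpha_a/p\rfloor=\sum_a\sum_{j\ge2}\lfloor\alpha_a/p^j\rfloor\le\frac{rk}{p(p-1)} .$$
Hence $h\in B\otimes\mathbb Z_{(p)}$. It follows that $h$ is integral over the discrete valuation ring $\mathbb Z[v]_{p\mathbb Z[v]}$, in which $\gamma$ is a unit. In both cases the coefficients are $p$-integral. ∎

### Averages

The ring homomorphisms $B[1/\gamma]\to\mathbb C$ form a complex manifold. The map $v$ makes it a finite unramified covering of the complement of $\{\gamma=0\}$ in a complex affine space. Let $\Omega_0$ be the part lying over the region where $1<|v_j|<2$ for all $j$. Give it the pull-back of Lebesgue measure, which has finite total mass.

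Fix a relatively compact open set $\Omega\subset\Omega_0$ that $v$ maps isomorphically onto a polydisc. Write $\langle\,\cdot\,\rangle$ for the average over $\Omega$. At a point whose coordinates $v_j$ are algebraically independent over $\mathbb Q$, the homomorphism $B\to\mathbb C$ is injective. So a nonzero element of $B$ does not vanish identically on $\Omega$.

If $W\ne0$ is a wedge product of $N$ vectors with components in $B\otimes\mathbb Q$, put
$$m(W)=\frac1N\,\big\langle\log|W|^2\big\rangle ,$$
using the standard Hermitian norms.

The $x_j$ are bounded on $\Omega$, and $f$ has at most $e^{Ck}$ components. Lemma 6.1(1) therefore gives
$$|\xi^\alpha f/\alpha!|\le e^{Ck}\quad\text{on }\Omega,\qquad|\alpha|\le rk. \tag{6.2}$$

**Lemma 6.2.** *If $W^{\mathrm{full}}\ne0$, then $m(W^{\mathrm{full}})\ge-Ck$.*

*Proof.* Let $N=\binom{rk+r}{r}$, and let $w$ be a nonzero component of $W^{\mathrm{full}}$. By (5.1), $w$ is an $N\times N$ minor of the matrix with rows $\partial^\alpha f/\alpha!$. By Lemma 6.1(2), $w'=(\beta_k\gamma^{C_0k})^Nw$ is integral over $\mathbb Z[v]$. Its norm is therefore a nonzero polynomial in $\mathbb Z[v]$.

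On a torus with all radii at least one, the logarithm of the absolute value of a nonzero integer polynomial has nonnegative mean. This follows by applying Jensen's formula in each variable. The norm of $w'$ is the product of its values on the sheets of the covering. Hence
$$\int_{\Omega_0}\log|w'|\ge0 .$$

The functions $\gamma$ and $\gamma x_j$ are bounded on $\Omega_0$, because they are integral over $\mathbb Z[v]$ and $v$ is bounded. Lemma 6.1(1) gives $|w'|\le N!\,e^{CkN}$ on all of $\Omega_0$. As $\log N\le Ck$, it follows that $\int_{\Omega_0\setminus\Omega}\log|w'|\le CkN$. Therefore $\int_\Omega\log|w'|\ge-CkN$. Finally, $|W^{\mathrm{full}}|\ge|w|\ge e^{-CkN}|w'|$ on $\Omega$. ∎

A nonzero vector $W$ with components in $B\otimes\mathbb Q$ defines a rational map from $Z$ to a projective space. Let $\deg_j(W)$ be the intersection number $\mathcal O(1)^j\cdot H^{n-j}$ on the closure of its graph. Suppose the components of $W$ represent global sections of a line bundle $L$. On a resolution of the graph, $\mathcal O(1)$ is the moving part of the linear system they span. Hence
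$$\deg_j(W)\le I_j(L). \tag{6.3}$$

**Lemma 6.3.** *Let $a,b$ range over a subset of $\{1,\dots,r\}$ with $j\geq1$ elements. For every such $W$,*
$$\big\langle\det\big(\xi_a\bar\xi_b\log|W|^2\big)\big\rangle\le C\deg_j(W),$$
*with $C$ independent of $W$.*

*Proof.* Slice $\Omega$ by fixing $u$. The fields $\xi_a$ are tangent to the slices. For almost every slice, the coordinates of $u$ are algebraically independent over $\mathbb Q$. Such a slice is connected, so all its points induce the same embedding $\sigma:R\to\mathbb C$. The slice is then an open subset of the conjugate projective variety $Z_\sigma$.

Let $\omega$ be the Fubini–Study form of the projective embedding of $Z_\sigma$. The affine coordinates and the coefficients $\xi_az_i$ are bounded on $\Omega$. So, uniformly in the slice, $\omega$ dominates a positive multiple of the Euclidean form in $z$, and the $\xi_a$ are bounded.

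Put $\vartheta=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log|W|^2\ge0$ on the locus $W\neq0$. The determinant in the statement is at most $C$ times the product of the $j$ largest Euclidean eigenvalues of $\vartheta$. Its integral over the slice is therefore at most $C\int\vartheta^j\wedge\omega^{n-j}$, where the last integral is over $U_\sigma\setminus\{W=0\}$.

That integral is the corresponding intersection number on the graph over $Z_\sigma$. It equals $\deg_j(W)$, because the graph is defined over $\operatorname{Frac}R$ and intersection numbers are invariant under field extension. Now integrate over $u$. ∎

Consider Proposition 4.1 for $j$ commuting fields among $\xi_1,\dots,\xi_r$, and for vectors $g_1,\dots,g_N$ with components in $B\otimes\mathbb Q$ such that $W_k\ne0$. Average it over $\Omega$. Concavity of the logarithm and Lemma 6.3 give
$$m(W_k)\le m(W_0)+Ck+\sum_{i=0}^{k-1}\Big(1-\frac{N_i}{N_k}\Big)\log\rho_i,\qquad \rho_i=\frac{\deg_j(W_i)^{1/j}}{(i+1)NN_i}. \tag{6.4}$$
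In this formula $N_i=\binom{i+j}{j}$.

## 7. Proof of the inequality in Theorem B

For rational $\tau>0$ put $J(\tau)=I_s(\Lambda+\tau H)$. This function is nondecreasing, and $J(\tau)\le C(1+\tau)^s$. We must bound it below by a positive constant.

Fix a rational $\varepsilon\in(0,1]$. We may assume that $J(4\varepsilon)\le1$. Choose $k$ divisible by $4$, with $D=\varepsilon k$ an integer, and so large that $W^{\mathrm{full}}\ne0$. For $s\le b\le r$ put
$$\Sigma_b=\{\alpha\in\mathbb N^b:\ \alpha_1+\dots+\alpha_s\le k,\ \ \alpha_{s+1},\dots,\alpha_b\le k\},\qquad W^{(b)}=\bigwedge_{\alpha\in\Sigma_b}\frac{\xi^\alpha f}{\alpha!}.$$
Each $W^{(b)}$ is a wedge product of some of the factors of $W^{\mathrm{full}}$, so it is nonzero.

We will twice use the following bound. For $C_1\ge1$, all the terms of the sum below are nonnegative, and
$$\sum_{i=0}^{k-1}\log\frac{C_1k}{i+1}=\log\frac{(C_1k)^k}{k!}\le k\log(eC_1). \tag{7.1}$$

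**Step 1: an upper bound along $\mathcal E$.** Apply (6.4) to $\xi_1,\dots,\xi_s$, with $N=1$ and $g_1=f$. Then $W_k=W^{(s)}$, and $m(W_0)\le Ck$ by (6.2).

Since $\Lambda$ is pseudo-effective, so is $(i+1)N_i\big(\Lambda+\frac D{i+1}H\big)-L_i$. Lemma 5.2 and (6.3) give
$$\rho_i\le J\Big(\frac D{i+1}\Big)^{1/s}\le\frac{C_1k}{i+1}\qquad(0\le i<k).$$
For the $k/4$ indices with $k/4\le i<k/2$, we have $\rho_i\le J(4\varepsilon)^{1/s}\le1$. For these indices we also have $N_i/N_k\le(i+1)/(k+1)\le1/2$, because $d_i$ is nondecreasing. Bounding the remaining terms by (7.1), we get
$$m(W^{(s)})\le Ck+\frac k{8s}\log J(4\varepsilon). \tag{7.2}$$

**Step 2: the remaining directions.** Let $s<b\le r$. Apply (6.4) to the single field $\xi_b$ and the $N=|\Sigma_{b-1}|$ vectors $\xi^\alpha f/\alpha!$ with $\alpha\in\Sigma_{b-1}$. Now $N_i=i+1$, and up to sign $W_0=W^{(b-1)}$ and $W_k=W^{(b)}$.

By Lemma 6.1(1), the components of $W_i$ are polynomials in $x$ of degree at most $C_0kN(i+1)$. Their poles on $Z$ are bounded by that multiple of a fixed effective divisor. So (6.3) gives $\deg_1(W_i)\le CkN(i+1)$, that is, $\rho_i\le Ck/(i+1)$. By (7.1),
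$$m(W^{(b)})\le m(W^{(b-1)})+Ck. \tag{7.3}$$

**Step 3: a lower bound.** The product $W^{\mathrm{full}}$ is obtained from $W^{(r)}$ by adding at most $Ck^r$ further factors, each satisfying (6.2). Hadamard's inequality and Lemma 6.2 give
$$\big\langle\log|W^{(r)}|^2\big\rangle\ge\big\langle\log|W^{\mathrm{full}}|^2\big\rangle-Ck^{r+1}\ge-Ck^{r+1}.$$
Since $|\Sigma_r|\ge k^r/s!$, this gives
$$m(W^{(r)})\ge-Ck. \tag{7.4}$$

Combine (7.2), (7.3) and (7.4), and divide by $k$. We obtain $\log J(4\varepsilon)\ge-C$, with $C$ independent of $\varepsilon$. Hence $\nu(\Lambda)\ge s$. This completes the proof of Theorem B. ∎

## 8. Foliated pairs

Let $q:Z\to Y$ be a surjective morphism with connected fibres between smooth projective varieties. A prime divisor on $Z$ is *horizontal* if it dominates $Y$, and *vertical* otherwise. Put
$$\operatorname{Ram}(q)=\sum_\Pi(e_\Pi-1)\Pi.$$
Here $\Pi$ runs over the prime divisors whose image is a divisor, and $e_\Pi$ is the multiplicity of $\Pi$ in the pull-back of its image. We use the following result.

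**Theorem 8.1** (Campana–Păun [CP19, Theorem 3.4]). *Let $\Gamma$ be a $\mathbb Q$-divisor on $Z$ with simple normal crossing support and coefficients in $[0,1]$. Let $\Gamma^{\mathrm{hor}}$ be its horizontal part. If $K_Z+\Gamma$ is pseudo-effective, then so is $K_{Z/Y}+\Gamma^{\mathrm{hor}}-\operatorname{Ram}(q)$.*

*Proof of Theorem C.* Put $L=K_{\mathcal E}+\Delta+P$. Since $\mathcal E^a\subset\mathcal F^a$, we may assume that $\mathcal E\ne\mathcal E^a$.

Apply flattening and resolution to the rational map defining $\mathcal E^a$. We obtain smooth projective varieties $Z$ and $Y$, a log resolution $\pi:Z\to X$ of $(X,\Delta)$, and a morphism $q:Z\to Y$ with connected fibres, with the following properties.

- The morphism $q$ induces $\mathcal H:=\mathcal E_Z^a$, and $\mathcal E_Z=q^{-1}\mathcal E_Y$ for a foliation $\mathcal E_Y$ on $Y$.
- Every prime divisor whose image in $Y$ has codimension at least two is $\pi$-exceptional.

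Write
$$K_{\mathcal E_Z}+\Gamma^h+\Gamma^v-G=\pi^*(K_{\mathcal E}+\Delta),$$
where $\Gamma^h,\Gamma^v,G$ are effective without common components, $\Gamma^h$ is horizontal, and $\Gamma^v$ is vertical. The divisor $G$ is $\pi$-exceptional because $\Delta\ge0$. Horizontal divisors are not $\mathcal H$-invariant. So by $(*)$, the coefficients of $\Gamma^h$ are at most one.

*Claim.* There is an effective $\pi$-exceptional divisor $G_1$ such that $K_{\mathcal H}+\Gamma^h+\pi^*P+G_1$ is pseudo-effective.

This is clear if $\mathcal H=0$, so suppose $\mathcal H\neq0$. Pull back the twisted form defining $\mathcal E_Y$, and let $\Xi\ge0$ be its divisor of zeros. Then $K_{\mathcal E_Z}\sim K_{Z/Y}+q^*K_{\mathcal E_Y}-\Xi$. Therefore
$$K_Z+\Gamma^h+\pi^*P\ \sim_{\mathbb Q}\ \pi^*L+G+\Xi-\Gamma^v+q^*(K_Y-K_{\mathcal E_Y}).$$
Since $\Gamma^v$ is vertical, this class becomes pseudo-effective after adding $q^*A_Y$, for a sufficiently ample divisor $A_Y$ on $Y$.

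Let $H$ be ample on $Z$ and let $\delta>0$ be rational. By Bertini's theorem, we can choose effective divisors $\Gamma_1\sim_{\mathbb Q}\pi^*P+\delta H$ and $\Gamma_2\sim_{\mathbb Q}q^*A_Y$, with $\Gamma_2$ vertical, such that $\Gamma^h+\Gamma_1+\Gamma_2$ satisfies the hypotheses of Theorem 8.1. It follows that $K_{Z/Y}-\operatorname{Ram}(q)+\Gamma^h+\Gamma_1$ is pseudo-effective. Letting $\delta\to0$, so is
$$K_{Z/Y}-\operatorname{Ram}(q)+\Gamma^h+\pi^*P.$$

Pull back the local volume forms of $Y$. Their divisor of zeros is $\operatorname{Ram}(q)+G_1$, where $G_1\ge0$ is supported on divisors whose images have codimension at least two. Thus $G_1$ is $\pi$-exceptional and $K_{\mathcal H}+G_1\sim K_{Z/Y}-\operatorname{Ram}(q)$. This proves the claim.

Now let $\mathcal E_0=\mathcal E_Z\cap\mathcal F_Z^a$ and $\Lambda=K_{\mathcal E_Z}-K_{\mathcal E_0}$. Since $\mathcal H\subset\mathcal E_0\subset\mathcal E_Z$, the algebraic part of $\mathcal E_0$ is $\mathcal H$. The first assertion of Theorem B, applied with both foliations equal to $\mathcal E_0$, shows that $K_{\mathcal E_0}-K_{\mathcal H}$ is pseudo-effective. Hence
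$$\pi^*L+G+G_1-\Lambda\ \sim_{\mathbb Q}\ (K_{\mathcal E_0}-K_{\mathcal H})+(K_{\mathcal H}+\Gamma^h+\pi^*P+G_1)+\Gamma^v$$
is pseudo-effective. Lemma 2.1 and Theorem B give
$$\nu(L)\ge\nu(\Lambda)\ge\operatorname{rk}\mathcal E-\operatorname{rk}(\mathcal E\cap\mathcal F^a).\qquad∎$$

*Proof of Theorem A and Corollary D.* Let $(\mathcal E,\Delta)$ be as in Corollary D. Apply Theorem C with $P=-(K_{\mathcal E}+\Delta)$ in case (1), and with $P=0$ in case (2). In both cases $\nu(K_{\mathcal E}+\Delta+P)=0$. Hence
$$\mathcal E\subset\mathcal F^a\qquad\text{for every $p$-closed foliation }\mathcal F\supset\mathcal E.$$
Taking $\mathcal E=\mathcal F$ proves Theorem A.

In general, $\mathcal F^a$ is defined by its rational first integrals, and these are first integrals of $\mathcal E$. So $\overline{\mathcal E}\subset\mathcal F^a\subset\mathcal F$. The foliation $\overline{\mathcal E}$ is algebraically integrable, hence $p$-closed. It is therefore the smallest $p$-closed foliation containing $\mathcal E$.

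Finally, suppose a $p$-closed foliation $\mathcal F$ is generated by subfoliations of this kind. They all lie in $\mathcal F^a$, so $\mathcal F=\mathcal F^a$. ∎

**Remark 8.2.** Condition $(*)$ also holds, with $\Delta=0$, for a corank one foliation on a smooth variety that has local holomorphic first integrals everywhere. Such a first integral is locally constant on the singular set. So every divisor whose centre lies in the singular set is invariant. All other divisors have nonnegative discrepancy, because regular foliations are canonical [AD13, Lemma 3.10]. Thus Theorem C contains the integrability statement in both cases of [Liu26b, Theorem B], as well as [Liu26b, Theorem C].
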